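\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bj}{\mathbf{j}}

\title{Superdiffusion in the Heisenberg chain at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simulations, kinetic theory and neutron scattering indicate that in a thermal state of the isotropic spin-$1/2$ Heisenberg chain, magnetization spreads with the exponent $2/3$ of the KPZ universality class.

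We prove this prediction at every nonzero temperature, for both the ferromagnet and the antiferromagnet. The second spatial moment of the spin correlation function is $t^{4/3+o(1)}$, and the magnetization transferred across a bond has variance $t^{2/3+o(1)}$. The proof rests on a Burke property for the quantum Gibbs state: scattering a spin of dimension $d$ through the chain defines a symmetry of the state and of the dynamics, with range of order $d^2$.
\end{abstract}

\section{Introduction}
The Heisenberg chain is the basic example of an integrable quantum spin system. To define it, let $\sigma_x=(\sigma_x^1,\sigma_x^2,\sigma_x^3)$ be the Pauli matrices at $x\in\Z$, put $S_x=\sigma_x/2$, and let
\[H=\sum_x S_x\cdot S_{x+1},\qquad O(t)=e^{itH}Oe^{-itH}.\]
For $\beta\in\R$, let $\omega$ be the unique infinite-volume Gibbs state, with formal density $e^{-\beta H}$. Positive $\beta$ describes the antiferromagnet. Negative $\beta$ describes the ferromagnet at temperature $1/|\beta|$, up to a reversal of time which does not affect our results.

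Magnetization is locally conserved:
\begin{equation}\label{eqn: continuity}
S^3_x(t)-S^3_x=h_{x-1}(t)-h_x(t),\qquad h_x(t):=\int_0^t j_x(t')\,\dd t',\qquad j_x:=(S_x\times S_{x+1})^3.
\end{equation}
The transferred magnetization $h_x(t)$ plays the role of a height function. We study its variance, together with the correlation function
\[C(x,t):=\operatorname{Re}\,\omega(S_x^3(t)S_0^3).\]

Anomalous spin transport in this model was found numerically by \v{Z}nidari\v{c} \cite{Z}. Ljubotina, \v{Z}nidari\v{c} and Prosen \cite{LZP} observed that $C(\cdot,t)$ has width $t^{2/3}$ and resembles the stationary KPZ two-point function. Gopalakrishnan and Vasseur \cite{GV} explained the exponent by a kinetic theory of large bound states, later identified with classical solitons \cite{DGIV}. These arguments assume generalized hydrodynamics; see \cite{GV2} for a survey and \cite{KUD} for recent work. The same exponent is predicted at all nonzero temperatures \cite{DSM, GV2}. Finite temperature is the setting of the neutron scattering experiment \cite{Sch}.

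Much less has been established rigorously. Prosen \cite{P} bounded the high-temperature diffusion constant away from zero using an almost conserved quadratic operator. Medenjak, Karrasch and Prosen \cite{MKP} bounded it below by the curvature of the Drude weight; see also Doyon \cite{D}. Ilievski, De Nardis, Medenjak and Prosen \cite{IDMP} evaluated this bound by the thermodynamic Bethe ansatz and found that it diverges. They pointed out that this leaves the exponent undetermined. We know of no published proof of the exponent.

Our method has parallels in the theory of stationary polymers. By the Burke property of O'Connell and Yor \cite{OY}, adding a level to their polymer preserves the Brownian law of the height profile, and changes the height by a stationary process. Sepp\"al\"ainen and Valk\'o \cite{SV} used this to find the order of the variance. Noack and Sosoe \cite{NS} reached all central moments, up to a factor $n^\epsilon$, in three steps. They pair the height with polynomials in the boundary data by integration by parts. They truncate the data to the window that matters. They then close two inequalities at the KPZ exponents.

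Our lower bound adapts the pairing step to the Heisenberg chain. The analogue of the extra level is a large auxiliary spin, and the KMS condition replaces Gaussian integration by parts. The convexity and Markov inequality arguments available for polymers have no counterpart here. In their place we average over a commuting family of symmetries, on all length scales at once. The main obstacle at finite temperature is that $\omega$ is neither a product state nor a trace, so the auxiliary spin does not evolve as a Markov chain.

The algebraic identities in Lemma \ref{lem: algebra} are classical \cite{Su, KRS, AJ}. Ilievski, Medenjak and Prosen \cite{IMP} used the same auxiliary spins to construct charges which are quasilocal at infinite temperature. The loss of memory in Proposition \ref{prop: memory} is a quantitative form of the asymptotic completeness of K\"ummerer and Maassen \cite{KM}. The operator $Q$ in Lemma \ref{lem: upsilon} is the Yangian generator used in \cite{P}.

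We determine exponents only. Sharp constants, the scaling function, and other models such as the Hubbard chain are not treated here.

\subsection{Main Results}
Let $\mu_k$ be the spectral measure of the current at wave number $k\in[-\pi,\pi]$:
\[\int e^{i\nu t}\mu_k(\dd\nu)=\sum_x e^{ikx}\omega(j_0j_x(t)).\]

\begin{theorem}\label{thm: main}
For every $\beta\in\R$ and $\epsilon>0$, there is a $t_0$ such that for all $t\ge t_0$,
\begin{align}
t^{2/3-\epsilon}&\le \omega(h_0(t)^2)\le t^{2/3+\epsilon},\label{eqn: main1}\\
t^{4/3-\epsilon}&\le \sum_x x^2C(x,t)\le t^{4/3+\epsilon},\label{eqn: main2}\\
t^{-2/3-\epsilon}&\le \mu_k([-1/t,1/t])\le t^{-2/3+\epsilon}\qquad\text{for }|k|\le t^{-2/3-\epsilon}.\label{eqn: main3}
\end{align}
\end{theorem}
Thus the dynamical exponent is $3/2$. At $k=0$, \eqref{eqn: main3} is the integrated form of the predicted divergence $|\nu|^{-1/3}$ of the spin conductivity.

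The main tool is the following Burke property. Let $\M$ be the von Neumann algebra generated by the spins in the state $\omega$, and let $\|O\|_2=\omega(O^*O)^{1/2}$. For finitely supported $\varphi:\Z\to\mathbb{C}$, with $\ell^2$ norm $\|\varphi\|$, we write $O(\varphi)=\sum_x\varphi(x)O_x$.

\begin{theorem}\label{thm: burke}
There is a $d_0=d_0(\beta)$ with the following property. For each integer $d\ge d_0$, there are an automorphism $\Phi_d$ of $\M$ and self-adjoint operators $N_x=N_x^{(d)}\in\M$ such that
\begin{equation}\label{eqn: burke}
\Phi_d(h_x(t))=h_x(t)+N_x(t)-N_x\quad\text{ and }\quad \|N(\varphi)\|_2\le Cd^2\|\varphi\|.
\end{equation}
The $\Phi_d$ preserve $\omega$. They commute with each other and with the dynamics, translations and spin rotations.
\end{theorem}

\subsection{Outline of paper}
Section \ref{sec: basics} collects standard properties of $\omega$ and relates the three quantities in Theorem \ref{thm: main}. In Section \ref{sec: IBP}, we integrate by parts to show that two thermodynamic constants do not vanish.

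In Section \ref{sec: scattering}, we introduce the auxiliary spin and prove that it forgets its initial state after order $d^2$ sites. Theorem \ref{thm: burke} is deduced in Section \ref{sec: burke}.

In Section \ref{sec: estimates}, we estimate the effect of products of the $\Phi_d$ on the current, and derive the two inequalities which give Theorem \ref{thm: main}.

\section{Preliminaries and notation}\label{sec: basics}
Constants $C,c>0$ may depend on $\beta$ and on fixed exponents. They do not depend on $d$, $t$ or positions unless we say so. Repeated indices $a,b,c,e\in\{1,2,3\}$ are summed, and $\sigma^0=1$. A \emph{string} $\sigma_X$ is a product of Pauli matrices at $|X|$ distinct sites. An operator is a \emph{vector} if it lies in the spin-one isotypic component for global rotations. We write $H_I$ for the sum of the terms of $H$ supported in an interval $I$, and $P_{x,x+1}=(1+\sigma_x\cdot\sigma_{x+1})/2$ for the transposition.

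\subsection{The Gibbs state}
Let $\A$ be the algebra of local operators. We denote by $\A_{\le y}$ and $\A_{>y}$ the subalgebras of the half-lines, and by $\M_{\le y}$ and $\M_{>y}$ their weak closures. We use the following results of Araki \cite{A}; see also \cite{BR, BCP}.
\begin{itemize}
\item[(G1)] For $O\in\A$, the function $O(t)$ is entire. For $t$ in a compact subset of $\mathbb{C}$, it is bounded, and lies within $Ce^{-cm}$ in norm of an operator supported within distance $m$ of the support of $O$. The same holds for the dynamics of $H_I$, uniformly in $I$. The state $\omega$ is the only one satisfying the KMS condition $\omega(OO')=\omega(O'O(i\beta))$.
\item[(G2)] For $O\in\M_{\le0}$ and $O'\in\M_{>m}$,
\[|\omega(OO')-\omega(O)\omega(O')|\le Ce^{-cm}\|O\|\|O'\|.\]
\end{itemize}
For a local perturbation $V$, the operator $e^{-\beta(H_I+V)/2}e^{\beta H_I/2}$ and its inverse are ordered exponentials of $V(i\tau)$. They are bounded by (G1). Hence cutting a bond, or attaching a finite system to an endpoint, changes a Gibbs state by a bounded factor in the operator order. With uniqueness of the KMS state, this gives:
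\begin{itemize}
\item[(G3)] We have $\omega\le C_1\,\omega|_{\A_{\le0}}\otimes\omega|_{\A_{>0}}$. Suppose a fixed finite-dimensional system, with normalized trace $\tr$, is coupled to an endpoint of $I$ by a fixed interaction. The resulting Gibbs state lies between two positive multiples of $\tr\otimes\,\omega|_I$, uniformly in $I$, and converges to $\omega$ on $\A$ as $I\uparrow\Z$.
\end{itemize}

The state $\omega$ is invariant under translations, reflections and rotations. It is also invariant under the anti-automorphism $\sigma_x\mapsto-\sigma_x$, so strings of odd length have mean zero. We define $\gamma_r$ by $\gamma_0=1$ and $\omega(\sigma_0^a\sigma_r^b)=\gamma_r\delta_{ab}$ for $r\ne0$.

We identify $\M$ with a dense subspace of the GNS Hilbert space, with inner product $\langle O,O'\rangle=\omega(O^*O')$. Note that $\|ZO\|_2\le\|Z\|\|O\|_2$. On bounded subsets of $\M$, convergence in $\|\cdot\|_2$ is strong convergence. We have $O(t)=e^{it\Li}O$ for a self-adjoint operator $\Li$. By (G1), $\A$ consists of analytic vectors, so it is a core for $\Li$.

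\subsection{A priori bounds}
Suppose a product contains a local factor of mean zero at distance at least $m$ from all other factors. By two applications of (G2), its expectation is $O(e^{-cm})$. We call such a factor \emph{isolated}.

Let $O=\sum_X a_X\sigma_X$ be a combination of strings of length at most $w$ in an interval of length $O(\ell)$. Then
\begin{equation}\label{eqn: moment}
\|O\|_2\le C(w)[O]_\ell,\qquad\text{where } [O]_\ell:=\max_X|a_X|\,\ell^{|X|/2}.
\end{equation}
Indeed, there are $O(\ell^{q/2}m^q)$ tuples of $q$ sites in which every entry is within distance $m$ of another. Hence $\sum_{x_1,\dots,x_q}|\omega(\sigma^{a_1}_{x_1}\cdots\sigma^{a_q}_{x_q})|\le C\ell^{q/2}$, which gives \eqref{eqn: moment}.

By (G1) and (G2), correlations at fixed times decay exponentially in space. For the wave packets
\begin{equation}\label{eqn: packets}
\varphi_m(x)=m^{-1/2}e^{ikx}\mathbf{1}_{\{1\le x\le m\}},
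\end{equation}
the spectral measures of the $j(\varphi_m)$ with respect to $\Li$ therefore converge weakly to $\mu_k$, and $\|h(\varphi_m,t)\|_2^2$ converges to
\begin{equation}\label{eqn: Gamma}
\Gamma_t(k):=\sum_xe^{ikx}\omega(h_0(t)h_x(t))=\int\frac{4\sin^2(\nu t/2)}{\nu^2}\mu_k(\dd\nu)\ge\frac{t^2}{2}\mu_k([-1/t,1/t]).
\end{equation}
By \eqref{eqn: continuity}, $2\sin^2(k/2)\Gamma_t(k)=\sum_xe^{ikx}(C(x,0)-C(x,t))$. The right side is bounded uniformly in $t$, because $\|S^3(\varphi)\|_2\le C\|\varphi\|$. Thus
\begin{equation}\label{eqn: variance}
\Gamma_t(k)\le\frac{C}{k^2},\qquad \omega(h_0(t)^2)=\int_{-\pi}^{\pi}\Gamma_t(k)\frac{\dd k}{2\pi},\qquad\sum_xx^2C(x,t)=\Gamma_t(0)+O(1).
\end{equation}

\section{Integration by parts}\label{sec: IBP}
Two constants control the argument. The first is the susceptibility.

\begin{lemma}\label{lem: chi}
We have $\chi:=\sum_{r\in\Z}\gamma_r>0$.
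\end{lemma}
\begin{proof}
Put $\sigma^\pm=(\sigma^1\pm i\sigma^2)/2$, $O_x=\sigma_x^+\sigma_x^-(i\beta)-\sigma_x^-\sigma_x^+$, and $S_I=\sum_{x\in I}S^3_x$. The KMS condition gives $\omega(O_x)=0$ and, for $x\in I$,
\[\omega(S_IO_x)=\omega(\sigma_x^-[S_I,\sigma_x^+])=1/2.\]
By (G1) and (G2), $\|\sum_{x\in I}O_x\|_2\le C|I|^{1/2}$. Cauchy--Schwarz now gives $\|S_I\|_2^2\ge c|I|$, while $\|S_I\|_2^2/|I|\to\chi/4$.
\end{proof}

The second constant pairs the current with a quadratic polynomial in the spins. It plays the role of the curvature of the limit shape for a polymer.

\begin{lemma}\label{lem: upsilon}
The sum $\Upsilon:=\sum_{x<x'}\omega\big(j_0\,(\sigma_x\times\sigma_{x'})^3\big)$ converges exponentially fast, and $\Upsilon\ne0$.
\end{lemma}
\begin{proof}
The largest gap between $j_0$, $\sigma_x$ and $\sigma_{x'}$ isolates one of them, which gives the convergence. If $\beta=0$, then $\Upsilon=1/2$. For $\beta\neq0$, we claim that
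\begin{equation}\label{eqn: upsilon}
\beta\Upsilon=-2\sum_{r\ge1}r\gamma_r.
\end{equation}
Let $Q=\sum_{-m\le x<x'\le m}(\sigma_x\times\sigma_{x'})^3$. We have $[P_{x,x+1},\sigma_x\times\sigma_{x+1}]=-2i(\sigma_x-\sigma_{x+1})$, so the contributions of the bonds inside $[-m,m]$ to $[H,Q]$ telescope. What remains is a sum of $O(m)$ terms. Each is a mean-zero operator at one of the endpoints, multiplied by at most one Pauli matrix. After multiplication by $j_0(t)$, either $j_0(t)$ or the endpoint operator is isolated, up to the tails in (G1). It follows that the $t$-derivative of $\omega(j_0(t)Q)$ tends to zero as $m\to\infty$. Thus $\omega(j_0(t)Q)\to\Upsilon$, locally uniformly in $t\in\mathbb{C}$.

Let $S=\sum_{x=1}^{m'}S^3_x$ with $m'>m$. By the KMS condition and \eqref{eqn: continuity},
\[\omega([S,Q])=\int_{-i\beta}^0\omega\big((j_0(t)-j_{m'}(t))Q\big)\,\dd t.\]
The left side equals $-2i\sum_{-m\le x\le0<x'\le m}\gamma_{x'-x}$. Letting $m'\to\infty$ and then $m\to\infty$ gives \eqref{eqn: upsilon}.

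The energy density $3\gamma_1/4$ is nonincreasing in $\beta$ and equals $-3\beta/16+O(\beta^2)$ near zero. Hence $\beta\gamma_1<0$. If $\beta<0$, then $e^{-\beta H_I}$ is a nonnegative combination of permutations $\pi$, and $\operatorname{Tr}(\pi\sigma_0^3\sigma_r^3)\ge0$ for each of them. So every $\gamma_r$ is nonnegative, and the sum in \eqref{eqn: upsilon} is positive.

If $\beta>0$, reflection positivity across a bond \cite{DLS} says that the matrix $(-\gamma_{r+r'-1})_{r,r'\ge1}$ is positive semidefinite. By Hamburger's theorem, $-\gamma_r=\int u^{r-1}\rho(\dd u)$ for $r\ge1$, with $\rho$ a positive measure of mass $-\gamma_1>0$. By (G2), $\rho$ has compact support in $(-1,1)$. Therefore $-\sum_{r\ge1} r\gamma_r=\int(1-u)^{-2}\rho(\dd u)>0$.
\end{proof}

\section{Scattering of a large spin}\label{sec: scattering}
Let $s=(s^1,s^2,s^3)$ be the irreducible spin of dimension $d$, and put $n=2s/d$. Let $\B$ be the algebra of $d\times d$ matrices. We write $\tr$ for the normalized trace on $\B$, and also for the corresponding partial trace. The operator $(1+2\sigma\cdot s)/d$ is a self-adjoint involution, so
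\[R_x:=\frac{1+\zeta}{2}+\zeta\,\sigma_x\cdot s,\qquad\zeta:=\frac{i\sqrt3}{d},\]
is unitary. It commutes with $s+S_x$. For $I=[x_0,x_1]$, define
\[U_I:=R_{x_1}\cdots R_{x_0},\qquad\Phi_d^I(O):=\tr(U_I^*OU_I).\]
Since $\tr$ is the only rotation-invariant state on $\B$, every rotation-invariant state $\rho$ on $I$ satisfies
\begin{equation}\label{eqn: invariant}
(\tr\otimes\rho)(U_I^*fU_I)=\tr f,\qquad f\in\B.
\end{equation}
Reflection followed by complex conjugation preserves $H$ and turns $U_I$ into the adjoint of $U_{-I}$. Each statement below therefore has a \emph{mirror image}.

\subsection{Algebraic identities}
\begin{lemma}\label{lem: algebra}
Let $H_I^-=H_I+\frac{3}{2d^2}\sigma_{x_0}\cdot s$ and $H_I^+=H_I+\frac{3}{2d^2}\sigma_{x_1}\cdot s$. Then $H_I^+U_I=U_IH_I^-$. Moreover, $\Phi_d^I\Phi_{d'}^I=\Phi_{d'}^I\Phi_d^I$.
\end{lemma}
\begin{proof}
From $iP_{1,2}(\sigma_1\times\sigma_2)=\sigma_1-\sigma_2$, we get
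$[P_{1,2},R_2R_1]=P_{1,2}[R_2,R_1]=\zeta(R_2-R_1)$.
Summing over bonds gives $2[H_I,U_I]=\zeta(U_IR_{x_0}^*-R_{x_1}^*U_I)$, which is the first claim.

For two commuting spins $s,s'$, put $J=s+s'$ and $K=s-s'$. Then
\begin{equation}\label{eqn: cross}
[J\cdot J,K]=4i\,s\times s'.
\end{equation}
Write $R=\zeta(u+\sigma\cdot s)$ and $R'=\zeta'(u'+\sigma\cdot s')$, and note that $v=(u'-u)/2$ is imaginary. Up to the factor $\zeta\zeta'$ and a common term commuting with $J\cdot J$, the products $RR'$ and $R'R$ are $\sigma\cdot(vK\pm\frac14[J\cdot J,K])$. Also, $K$ changes the total spin by at most one. Let $X$ act on total spin $l$ by a phase $\xi_l$, where
\[\xi_{l+1}(2v+l+1)=\xi_l(2v-l-1).\]
Then $X$ is unitary and $XRR'=R'RX$. Hence $XU_IU_I'=U_I'U_IX$, and the second claim follows on tracing out both spins.
\end{proof}

Regard $\B$ as a Hilbert space with inner product $\tr(f^*f')$. It carries two commuting spins, $\lambda^af=s^af$ and $\varrho^af=-fs^a$. From now on, $J=\lambda+\varrho$ and $K=\lambda-\varrho$. Define $\Lambda\ge0$ by $J\cdot J=\Lambda(\Lambda+1)$. Its eigenspaces are irreducible, its eigenvalues are $0,\dots,d-1$, and its kernel consists of the scalars. Since $J\cdot K=0$, we have $K=K_++K_-$, where $K_\pm$ changes $\Lambda$ by $\pm1$.

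Write $R^*fR=\sum_{\alpha=0}^3(V_\alpha f)\sigma^\alpha$. Then
\[V:=\sum_\alpha V_\alpha\otimes\sigma^\alpha=\Big(\frac{1-\zeta}{2}-\zeta\,\sigma\cdot\lambda\Big)\Big(\frac{1+\zeta}{2}-\zeta\,\sigma\cdot\varrho\Big).\]
Multiplying out and using \eqref{eqn: cross}, we find
\begin{align}
V_0&=1-\frac{3}{2d^2}J\cdot J,& V_a&=-\frac{\zeta}{2}J^a+\frac{3}{2d^2}\big(K_-^a(\Lambda+1)-K_+^a\Lambda\big),\label{eqn: V}\\
V^*V&=1-\frac{6}{d^2}\,\sigma\cdot\varrho,& V_a+V_a^*&=\frac{3}{d^2}K^a.\label{eqn: Vstar}
\end{align}

\subsection{Polynomials}\label{sec: polynomials}
A \emph{polynomial of order $q$} is a combination of monomials of bounded degree in $n^1,n^2,n^3$, with coefficients $O(d^{-q})$. Its norm is $O(d^{-q})$. We have $[n^a,n^b]=2id^{-1}\varepsilon_{abc}n^c$ and $n\cdot n=1-d^{-2}$. Thus, to leading order, $n$ is a classical unit vector.

The trace of a monomial is its average over the unit sphere, up to $O(1/d)$. For a power of one component of $n$, this is a Riemann sum approximation, and the general case follows by polarization.

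Since $R^*fR-f=R^*[f,R]$, each $V_a$ raises the order by one. By \eqref{eqn: V}, $V_0-1$ raises it by two. Finally, $R=e^{i\pi\sigma\cdot n/3}$ to leading order, so
\begin{equation}\label{eqn: rotation}
R^*\sigma^aR=D^{ab}\sigma^b+D^{a0}.
\end{equation}
Here all coefficients are self-adjoint, and $D^{a0}$ has order one. Up to order one, $D=(D^{ab})$ is the rotation through $2\pi/3$ about the axis $n$. In particular, $\|D\|\le1+C/d$ as a matrix over $\B$.

The angle is chosen so that the spin-one character $1+2\cos(2\pi/3)$ vanishes. By Schur's lemma, \emph{averaging this rotation over its axis annihilates every vector.}

\subsection{Loss of memory}
On $\B\otimes\A$, the norm $\|\cdot\|_2$ refers to $\tr\otimes\,\omega$.

\begin{proposition}\label{prop: memory}
Let $d$ be sufficiently large, $f\in\B$, and $X=U_I^*fU_I$. Then
\[\|X-\tr X\|_2^2\le Ce^{-c|I|/d^2}\langle f,\Lambda f\rangle.\]
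\end{proposition}

We use $\Lambda$ as a Lyapunov function. This requires expansions in $1/d$ which are uniform over the whole range $1\le\Lambda<d$. Assign degree $1$ to the letters $J^a$ and $\Lambda$, degree $0$ to $K^a/d$, and degree $-1$ to $d^{-1}$ and $(2\Lambda+1)^{-1}$. Let $\Sy^q$ consist of the combinations, with bounded coefficients, of words of bounded length and total degree at most $q$. Each letter changes $\Lambda$ by at most one, so
\begin{equation}\label{eqn: symbol}
\|(\Lambda+1)^{-1/2}T(\Lambda+1)^{-1/2}\|\le C\quad\text{ for }T\in\Sy^1.
\end{equation}
The identity $(2\Lambda+1)K_+=(\Lambda+1)K+\frac12[J\cdot J,K]$ shows that $K^a_\pm/d\in\Sy^0$. Since $[\Lambda,K]=K_+-K_-$ and $[K^a,K^b]=i\varepsilon_{abc}J^c$, a commutator of two letters loses one degree. Hence
\[[\Sy^q,\Sy^{q'}]\subset\Sy^{q+q'-1}.\]
For an operator $T$ on $\B$, define $\Delta_\alpha T$ by
\[V^*TV=T+\sum_{\alpha=0}^3(\Delta_\alpha T)\otimes\sigma^\alpha.\]

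\begin{lemma}\label{lem: generator}
We have $\Delta_a\Sy^1\subset d^{-1}\Sy^1$ and $\Delta_0\Sy^1\subset d^{-2}\Sy^1$. Moreover,
\begin{equation}\label{eqn: drift}
\Delta_0\Lambda\le-d^{-2}\Lambda\quad\text{ and }\quad\Delta_a\Delta_a\Lambda-2\Delta_0\Lambda\in d^{-3}\Sy^1.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eqn: V}, $V_a$ and $V_0-1$ lie in $d^{-1}\Sy^1\subset\Sy^0$. The first inclusion follows from \eqref{eqn: Vstar} and $V^*TV-T=V^*[T,V]+(V^*V-1)T$. Since $\sum_\alpha V_\alpha^*V_\alpha=1$,
\[2\Delta_0T=\sum_\alpha\big(V_\alpha^*[T,V_\alpha]+[V_\alpha^*,T]V_\alpha\big).\]
Here $V_0^*=V_0$, and $V_a^*=-V_a$ modulo $d^{-1}\Sy^0$. So each summand is $\pm[V_\alpha,[T,V_\alpha]]$ modulo $d^{-2}\Sy^1$. This gives the second inclusion.

Let $k_\pm(l)$ be the value of the rotation-invariant operator $K_\mp^aK_\pm^a$ on $\{\Lambda=l\}$. We have $k_-(0)=0$ and $k_+(l)+k_-(l)=d^2-1-l(l+1)$. Taking traces gives $(2l+1)k_+(l)=(2l+3)k_-(l+1)$. These relations determine
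\[k_+(l)=\frac{(l+1)(d^2-(l+1)^2)}{2l+1},\qquad k_-(l)=\frac{l(d^2-l^2)}{2l+1}.\]
The operator $\Delta_0\Lambda$ is also rotation invariant. On $\{\Lambda=l\}$, it equals
\[\frac{9}{4d^4}\big(l^2k_+(l)-(l+1)^2k_-(l)\big)=-\frac{9}{4d^4}\,\frac{l(l+1)(d^2+l(l+1))}{2l+1}\le-\frac{l}{d^2}.\]

For the last claim, we scatter through two sites in the singlet state $\psi$. Let $W=V^{(2)}V^{(1)}$, where the superscript is the site. Then
\[\langle\psi,W^*\Lambda W\psi\rangle=\Lambda+2\Delta_0\Lambda+\Delta_0\Delta_0\Lambda-\Delta_a\Delta_a\Lambda.\]
On the other hand, $\sigma_1\psi=-\sigma_2\psi$ gives $W\psi=\sum_\alpha A_\alpha\otimes\sigma_2^\alpha\psi$, with
\[A_0=V_0^2-V_aV_a,\qquad A_c=[V_c,V_0]-i\varepsilon_{abc}V_aV_b\in d^{-2}\Sy^1.\]
The operator $A_0$ is rotation invariant, so it commutes with $\Lambda$. By \eqref{eqn: invariant}, $\sum_\alpha A_\alpha^*A_\alpha=1$. Therefore
\[\langle\psi,W^*\Lambda W\psi\rangle-\Lambda=A_c^*[\Lambda,A_c]\in d^{-4}\Sy^2\subset d^{-3}\Sy^1.\qedhere\]
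\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: memory}]
We may assume $\tr f=0$ and $\tr f^*f=1$. Number the sites of $I$ from right to left. After $m$ sites, $f$ has become $X_m=W_mf\in\B\otimes\A$, where $W_m=V^{(m)}\cdots V^{(1)}$. For an operator $T$ on $\B$, put $\{T\}_m=\tr(X_m^*\,TX_m)$. This is an operator on the sites $1,\dots,m$, of norm at most $d\|T\|$, and
\begin{equation}\label{eqn: recursion}
\{T\}_{m+1}=\{T\}_m+\sum_\alpha\{\Delta_\alpha T\}_m\sigma^\alpha_{m+1}.
\end{equation}
Let $E_m=\omega(\{\Lambda\}_m)$, so that $E_m\ge\|X_m-\tr X_m\|_2^2$.

The operators obtained from $\Lambda$ by applying the $\Delta_\alpha$ are self-adjoint and annihilate the scalars. If such a $T$ lies in $d^{-q}\Sy^1$, and $O$ is supported on sites beyond $m$, then \eqref{eqn: symbol} and Cauchy--Schwarz give
\begin{equation}\label{eqn: relative}
|\omega(\{T\}_mO)|\le Cd^{-q}\|O\|E_m.
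\end{equation}
In particular, $E_{m+1}=(1+O(1/d))E_m$.

Let $L=\lceil\log^2d\rceil$ and $m\ge2L$. By \eqref{eqn: recursion},
\[E_{m+1}-E_m=\omega(\{\Delta_0\Lambda\}_m)+\omega(\{\Delta_a\Lambda\}_{m-L}\sigma^a_{m+1})+\sum_{x=m-L+1}^m\sum_\alpha\omega(\{\Delta_\alpha\Delta_a\Lambda\}_{x-1}\sigma_x^\alpha\sigma_{m+1}^a).\]
The second term is $O(d^{-10})$ by (G2). Drop the terms with $\alpha=0$, and move the index of the remaining braces back to $m-2L$. By \eqref{eqn: recursion} and \eqref{eqn: relative}, this costs $O(L^2d^{-3}E_m)$. Now factorize the expectations by (G2), and apply the second part of \eqref{eqn: drift}. We obtain
\[E_{m+1}-E_m=\Big(1+2\sum_{r=1}^L\gamma_r\Big)\omega(\{\Delta_0\Lambda\}_{m-2L})+O(L^2d^{-3}E_m+d^{-10}).\]
By Lemma \ref{lem: chi} and the first part of \eqref{eqn: drift}, this is at most $-\frac{\chi}{2}d^{-2}E_m+Cd^{-10}$ for large $d$. Since $E_0\ge1$, we have the following inequality of operators on $\B$, for all $m$:
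\begin{equation}\label{eqn: block}
\omega(W_m^*\Lambda W_m)\le\big(2e^{-\chi m/(2d^2)}+Cd^{-8}\big)\Lambda.
\end{equation}

To remove the additive error, fix an integer $M$ such that the factor in \eqref{eqn: block} is at most $1/(2C_1)$ when $m=Md^2$ and $d$ is large. Divide $I$ into $q$ blocks of this length and one shorter block. By (G3), $\omega$ is at most $C_1^q$ times the product of its restrictions to the blocks. Applying \eqref{eqn: block} to each block in turn gives $E_{|I|}\le3\cdot2^{-q}E_0$.
\end{proof}

\section{The Burke property: Proof of Theorem \ref{thm: burke}}\label{sec: burke}
Fix a large $d$. For $X\in\B\otimes\A$ and $y\in\Z$, let $X^{x}=U_{(x,y]}^*XU_{(x,y]}$. Suppose that $X\in\B\otimes\A_{>y'}$ with $y'\le y$. Expand $X^{y'}$ in an orthonormal basis of $\B$, and apply Proposition \ref{prop: memory} to each of the $d^2$ terms. For $x=y'-m$, we get
\begin{equation}\label{eqn: cauchy}
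\|X^{x}-\tr X^{y'-m}\|_2\le Cd^3e^{-cm/d^2}\|X\|.
\end{equation}
By (G3) and \eqref{eqn: invariant}, further conjugation on sites to the left increases this norm by a bounded factor. So \eqref{eqn: cauchy} holds for all $x\le y'-m$, and the strong limit
\[\iota_y(X):=\lim_{x\to-\infty}\tr X^x\in\M\]
exists. It is a $*$-homomorphism, since $\|X^x-\tr X^x\|_2\to0$. It satisfies
\begin{equation}\label{eqn: step}
\iota_y(X)=\iota_{y-1}(R_y^*XR_y),
\end{equation}
and it is the identity on $\A_{>y}$. We define
\[\Phi(O)=\Phi_d(O):=\iota_y(O)\quad\text{for }O\in\A_{\le y},\qquad N_y:=\iota_y(s^3).\]
The first definition does not depend on $y$. Both are covariant under translations and rotations. The mirror image of $\iota_y$ is
\[\bar\iota_y(X):=\lim_{x\to\infty}\tr(U_{(y,x]}XU^*_{(y,x]}).\]
It also satisfies \eqref{eqn: step}, it is the identity on $\A_{\le y}$, and it maps $\B\otimes\A_{>y}$ into $\M_{>y}$.

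\paragraph{Invariance of the state.} Let $\omega_I^\pm$ be the Gibbs states of $H_I^\pm$, where $I=[x_0,x_1]$. By Lemma \ref{lem: algebra},
\[\omega_I^-\big(U_{[x_0,y]}^*XU_{[x_0,y]}\big)=\omega_I^+\big(U_{(y,x_1]}XU_{(y,x_1]}^*\big).\]
By \eqref{eqn: cauchy} and (G3), each argument can be replaced by a fixed local operator, with an error that is small uniformly in large $I$. Letting $I\uparrow\Z$ gives $\omega\circ\iota_y=\omega\circ\bar\iota_y$.

In particular, $\omega\circ\Phi=\omega$, so $\Phi$ is an isometry for $\|\cdot\|_2$. Moving $y$ to the right by \eqref{eqn: step}, we also find $\langle\Phi(O),\iota_y(X)\rangle=\langle O,\bar\iota_y(X)\rangle$ for every $O\in\A$. Since $\|\iota_y(X)\|_2=\|\bar\iota_y(X)\|_2$, this forces $\iota_y=\Phi\circ\bar\iota_y$. Taking $X\in\A_{>y}$ shows that $\Phi$ is unitary, and that its inverse is its mirror image. Conjugation by this unitary extends $\Phi$ to an automorphism of $\M$, and
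\begin{equation}\label{eqn: supports}
\Phi(\M_{\le y})\subset\M_{\le y},\qquad\M_{>y}\subset\Phi(\M_{>y}),\qquad\iota_y(\B)\subset\M_{\le y}\cap\Phi(\M_{>y}).
\end{equation}

\paragraph{Commutation.} For $O,O'$ supported in the interior of $I$, Lemma \ref{lem: algebra} gives
\[\omega_I^-(O'\,U_I^*[H,O]U_I)=-\omega_I^-([H,O']\,U_I^*OU_I).\]
In the limit, $\langle O',\Phi\Li O\rangle=\langle\Li O',\Phi O\rangle$ on the core $\A$. Thus $\Phi$ commutes with $\Li$.

By Lemma \ref{lem: algebra} and (G3), $\omega\circ\Phi^I_d\le C(d)\omega$ on operators supported in $I$. So the $\Phi_d^I$ are bounded for $\|\cdot\|_2$, uniformly in $I$. It follows that $\Phi_d^I\Phi_{d'}^I(O)\to\Phi_d\Phi_{d'}(O)$, and Lemma \ref{lem: algebra} shows that $\Phi_d$ and $\Phi_{d'}$ commute.

\paragraph{Proof of \eqref{eqn: burke}.} Applying \eqref{eqn: step} to $s^3+S_x^3$ gives $N_x+\Phi(S_x^3)=N_{x-1}+S_x^3$. By \eqref{eqn: continuity}, the operator $N_x(t)-N_x+(1-\Phi)h_x(t)$ does not depend on $x$. It is therefore translation invariant, and by (G2) it equals its mean, which is zero.

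For $X=n^3$, Proposition \ref{prop: memory} gives \eqref{eqn: cauchy} without the factor $d^3$. Combining this with (G2), we get
\begin{equation}\label{eqn: N-decay}
|\omega(ZN_x)|\le Cd\,e^{-cx/d^2}\|Z\|\quad\text{ for }Z\in\M_{\le1},\ x\ge0.
\end{equation}
Taking $Z=N_0$ gives $\sum_x|\omega(N_0N_x)|\le Cd^4$, which implies the bound on $\|N(\varphi)\|_2$.\qed

\section{Estimates for the current: Proof of Theorem \ref{thm: main}}\label{sec: estimates}
For a finite multiset $A$ of integers $d\ge d_0$, let
\[\Phi_A:=\prod_{d\in A}\Phi_d,\qquad F_A(r):=\omega\big(j_0\,\Phi_A(j_r)\big).\]
Note that $|F_A(r)|\le1$. The argument has four steps.
\begin{enumerate}
\item The factors with $d^2\ll r$ do not reach across a distance $r$. The other factors feel each current only at second order in $1/d$. This gives roughly $|F_A(r)|\lesssim r^{-2}$, provided there are few of them.
\item If there are many factors with $d^2\gg r$, they rotate the current at random, and $F_A(r)$ is negligible.
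\item Averaging over a random $A$ with entries up to $d_*$ then reduces the current to size about $1/d_*$. By \eqref{eqn: burke}, it changes $h$ by order $d_*^2$. Hence $\Gamma_t^{1/2}\lesssim t/d_*+d_*^2$.
\item The pairing of $j$ with $N$ has order $d$. This gives a second inequality, which turns the upper bound into a lower bound. Both inequalities balance at dimension $t^{1/3}$.
\end{enumerate}

\subsection{Truncation}
Let $W=\sum_{d\in A}d^2$ and $O\in\M_{>y}$. Then there is an $O'\in\M_{>y-m}$, self-adjoint if $O$ is, with
\begin{equation}\label{eqn: truncation}
\|O'\|\le\|O\|\quad\text{ and }\quad\|\Phi_A(O)-O'\|_2\le CW^2e^{-cm/W}\|O\|.
\end{equation}
For empty $A$, the error is zero. Otherwise, Kaplansky's density theorem reduces us to local $O$. We then apply \eqref{eqn: cauchy} to one factor at a time, allowing $\lfloor md^2/W\rfloor$ extra sites for $\Phi_d$. The errors add, because each $\Phi_d$ is an isometry.

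\begin{lemma}\label{lem: second-order}
Suppose $Y:=\sum_{d\in B}d^{-1}\le1$. Let $L\ge2$ and $y=r-L$. Then $\Phi_B(j_r)=v+\Phi_B(u)$, where $u\in\M_{>y}$,
\[\|u\|\le CL^2Y^2,\qquad\text{and}\qquad|\omega(Zv)|\le Ce^{-cL}\|Z\|\quad\text{for }Z\in\M_{\le y}.\]
In particular, by the mirror image of this statement,
\begin{equation}\label{eqn: second-order}
|\omega(j_0\Phi_B(Z))|\le C(L^2Y^2+e^{-cL})\|Z\|\quad\text{ for }Z\in\M_{>L}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\bj=\sigma_r\times\sigma_{r+1}$. Let $\mathbf{O}$ range over the columns of operators
\[(\sigma_r^a)_a,\qquad(\sigma_{r+1}^a)_a,\qquad(\sigma_x^a\,\bj^b)_{a,b}\quad\text{with }y<x<r.\]
Every entry $O$ of $\bj$ or of an $\mathbf{O}$ satisfies
\begin{equation}\label{eqn: invisible}
|\omega(ZO)|\le Ce^{-cL}\|Z\|\quad\text{ for }Z\in\M_{\le y}.
\end{equation}
For $\sigma_x^a\,\bj^b$, this holds because either $\bj^b$ or the whole product is isolated, and strings of length three have mean zero.

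Consider a single $d$. By \eqref{eqn: rotation}, up to order two, conjugation by $R_{r+1}R_r$ takes $\sigma_r^a\sigma_{r+1}^b$ to
\[(D^{ae}\sigma_r^e+D^{a0})\Big(\Big(D^{bc}+\sum_{e'=1}^3(V_{e'}D^{bc})\sigma_r^{e'}\Big)\sigma_{r+1}^c+D^{b0}\Big).\]
We may take the self-adjoint part of this expression. The terms with $e\ne e'$ carry a factor $i$, so they become commutators and have order two. The remaining strings of length two have coefficient $\frac12(D^{ae}D^{bc}+D^{bc}D^{ae})$, up to order two. Antisymmetrizing this in $a,b$ makes it antisymmetric in $e,c$. Hence $\bj$ is taken to $D'\bj$, plus single Pauli matrices with coefficients of order one, plus terms of order two. The matrix $D'$ is the cofactor matrix of $D$, so $\|D'\|\le1+C/d$.

Moving the coefficients from $r-1$ to $y$ by \eqref{eqn: step}, we obtain, in operator norm,
\[\Phi_d(\bj)=G\,\bj+\sum_{\mathbf{O}}E_{\mathbf{O}}\mathbf{O}+O(L^2d^{-2}),\qquad\Phi_d(\mathbf{O})=G_{\mathbf{O}}\mathbf{O}+O(Ld^{-1}).\]
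Here $G$, $G_{\mathbf{O}}$, $E_{\mathbf{O}}$ are matrices over $\iota_y(\B)$, with $\|G\|,\|G_{\mathbf{O}}\|\le1+C/d$ and $\|E_{\mathbf{O}}\|\le C/d$.

Now apply the factors of $\Phi_B$ one after another. They are homomorphisms and preserve norms, so induction gives
\[\Phi_B(\bj)=G^B\bj+\sum_{\mathbf{O}}E^B_{\mathbf{O}}\mathbf{O}+O(L^2Y^2),\qquad\|G^B\|\le e^{CY},\quad\|E^B_{\mathbf{O}}\|\le CY.\]
By \eqref{eqn: supports}, the coefficients lie in $\M_{\le y}\cap\Phi_B(\M_{>y})$. So the remainder lies in $\Phi_B(\M_{>y})$, and we take $\Phi_B(u)$ to be a quarter of its third component. The bound for $v$ follows from \eqref{eqn: invisible}.
\end{proof}

\begin{lemma}\label{lem: far}
Let $A=A'\sqcup B$, $W=\sum_{d\in A'}d^2$ and $Y=\sum_{d\in B}d^{-1}$. For $|r|$ sufficiently large, with $L=\lceil\log^2|r|\rceil$,
\[|F_A(r)|\le C\big(L^4Y^4+W^2e^{-c|r|/W}+e^{-cL}\big).\]
\end{lemma}
\begin{proof}
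For $r<0$, \eqref{eqn: supports} and (G2) give $|F_A(r)|\le Ce^{-c|r|}$. Let $r>0$. We may assume $LY\le1$. By Lemma \ref{lem: second-order} and commutativity,
\[F_A(r)=\omega\big(\Phi_{A'}^{-1}(j_0)\,v\big)+\omega\big(j_0\,\Phi_B(\Phi_{A'}(u))\big).\]
We use \eqref{eqn: truncation} and its mirror image with $m=\lfloor r/2\rfloor$. At a cost $CW^2e^{-cr/W}$, we replace $\Phi_{A'}^{-1}(j_0)$ by an element of $\M_{\le r-L}$, and $\Phi_{A'}(u)$ by an element of $\M_{>L}$ of norm $O(L^2Y^2)$. The first term is then $O(e^{-cL})$, and the second is bounded by \eqref{eqn: second-order}.
\end{proof}

\subsection{Short distances}
\begin{lemma}\label{lem: near}
Given $\theta\in(0,1)$ and $\kappa>0$, there are $p$ and $C$ with the following property. If $A$ contains $d$ at least $p$ times and $|r|\le d^{2-2\theta}$, then $|F_A(r)|\le Cd^{-\kappa}$.
\end{lemma}
\begin{proof}
We may assume that $d$ is large. Put $\ell=d^{2-2\theta}$, $\delta=\ell^{1/2}/d=d^{-\theta}$ and $L=\lfloor\ell^{1/2}\rfloor$. Let $O$ be a vector made of strings of length at most $w$ in an interval $[x_0,x_1]$ of length $O(\ell)$. We claim that there is a vector $O'$, made of strings of bounded length in $[x_0-L,x_1]$, such that
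\begin{equation}\label{eqn: claim}
[O']_\ell\le C\delta[O]_\ell,\qquad|\omega(Z(\Phi_d(O)-O'))|\le Cd^{-\kappa-2}[O]_\ell\|Z\|\quad\text{for }Z\in\M_{\ge x_0}.
\end{equation}
The constants depend on $w$, $\theta$ and $\kappa$.

Granting this, start from $O=j_r$, with $x_0=\min(0,r)$ and $[j_r]_\ell\le\ell$. Apply the claim $p$ times. At each stage, move the unused factors of $\Phi_A$ onto $j_0$. By \eqref{eqn: supports}, this produces a $Z\in\M_{\ge0}$ with $\|Z\|\le1$. With \eqref{eqn: moment}, we get $|F_A(r)|\le C\ell\delta^p+Cd^{-\kappa}$. The lemma follows on taking $p$ large.

To prove the claim, normalize $[O]_\ell=1$ and let $y=x_0-L$. Write $\Phi_d(O)=\iota_{x_1}(O)$, and move the index down to $y$ by \eqref{eqn: step}. At each site, a term $f\sigma_X$ with $f$ a polynomial is replaced by a main term and corrections. The main term does nothing if the site is empty, and replaces $f\sigma^a$ by $fD^{ab}\sigma^b$ if it is occupied. By Section \ref{sec: polynomials}, there are four types of correction:
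\begin{center}
\begin{tabular}{clc}
type&effect on the site&factor\\ \hline
1&empty to occupied&$d^{-1}$\\
2&empty to empty&$d^{-2}$\\
3&occupied to empty&$d^{-1}$\\
4&occupied to occupied&$d^{-1}$
\end{tabular}
\end{center}
We stop expanding a term once it has received $q$ corrections, where $q$ is a large constant. All polynomials and strings then have bounded degree and length.

Consider the terms with $q_i$ corrections of type $i$ and a given final string $\sigma_{X'}$. The sites of types 1 and 4 belong to $X'$. Those of types 2 and 3 have $O(\ell)$ choices each. The initial string has length $|X'|-q_1+q_3$. Hence the total coefficient of each monomial is at most
\begin{equation}\label{eqn: count}
C\ell^{-(|X'|-q_1+q_3)/2}\,\ell^{q_2+q_3}\,d^{-q_1-2q_2-q_3-q_4}\le C\ell^{-|X'|/2}\delta^{q_1+q_2+q_3+q_4}.
\end{equation}

For the stopped terms, fix the initial string, the index $x$ at which we stopped, and the monomial. The monomial and the unprocessed part of the string give a factor in $\M_{\le x}$ of norm at most one. We estimate the remaining factor by \eqref{eqn: count} and \eqref{eqn: moment}. In total, the stopped terms are $O(\ell^{w+1}\delta^q)$ in $\|\cdot\|_2$. This is $O(d^{-\kappa-2})$ for large $q$.

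Every other term has the form $\iota_y(f)\sigma_{X'}$, with fewer than $q$ occupied sites in $(y,x_0)$. Choose an empty subinterval of $(y,x_0)$ of length at least $L/(2q)$, and let $X_1$, $X_2$ be the parts of $X'$ to its left and right. Replace the term by
\[\omega(\iota_y(f)\sigma_{X_1})\,\sigma_{X_2},\]
and let $O'$ be the resulting sum. By (G2), the total error against $Z$ is at most $d^Ce^{-cL/q}\|Z\|$.

Summing \eqref{eqn: count} over $X_1$ costs a bounded factor, since $L\le\ell^{1/2}$. So the terms with at least one correction contribute $O(\delta)$ to $[O']_\ell$. In the terms without corrections, $X_1$ is empty, and $\omega(\iota_y(f))=\tr f$ by \eqref{eqn: invariant}. Up to $O(1/d)$ in $[\,\cdot\,]_\ell$, their sum is the average of $O$ over rotations through $2\pi/3$, which is zero. This proves \eqref{eqn: claim}.

Finally, we replace $O'$ by its spin-one component. This projection is an integral of rotations against a bounded function, and it fixes $\Phi_d(O)$. It therefore preserves \eqref{eqn: claim} up to constants.
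\end{proof}

\subsection{Upper bound}
\begin{proposition}\label{prop: upper}
For every $\epsilon>0$, there is a $C$ such that for all $t\ge1$ and all $\varphi$,
\[\|h(\varphi,t)\|_2^2\le Ct^{4/3+\epsilon}\|\varphi\|^2.\]
\end{proposition}
\begin{proof}
Fix $\eta\in(0,1/2)$, and put $z=1-\eta$, $\delta=\eta/8$ and $z'=z+\eta\delta/2$. Let $d_*\ge d_0$ be a power of two. With $d$ ranging over the powers of two in $[d_0,d_*]$, define
\[\mathcal{G}:=\sum_dd^{-2z}(1-\Phi_d),\qquad\tau_*:=d_*^{2z}.\]
Then $e^{-\tau\mathcal{G}}=\E[\Phi_{A_\tau}]$, where the multiplicities in $A_\tau$ are independent Poisson variables with means $\tau d^{-2z}$. We first show that, uniformly in $d_*$,
\begin{equation}\label{eqn: summable}
\sum_r\int_0^{\tau_*}\E|F_{A_\tau}(r)|\,\dd\tau\le C.
\end{equation}
Bounded sets of $(r,\tau)$ can be ignored.

Suppose $\tau\le|r|^{z'}$. Apply Lemma \ref{lem: far}, with $A'$ consisting of the entries with $d^2\le|r|^{1-\delta}$. The variables $W$ and $Y$ are stochastically increasing in $\tau$, so we may take $\tau=|r|^{z'}$ when bounding their moments. The Poisson means entering $W$ are then at least one. Hence, for each $q$,
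\[\E[W^q]^{1/q}\le C(q)|r|^{z'+(1-\delta)\eta}=C(q)|r|^{1-\eta\delta/2}.\]
So $\E[W^2e^{-c|r|/W}]$ decays faster than any power of $|r|$. The size of $B$ is Poisson with mean at most $C|r|^{z'-(1-\delta)z}\le C|r|^\delta$, and $Y\le|r|^{-(1-\delta)/2}|B|$. Thus $\E[Y^4]\le C|r|^{-2+6\delta}$. This region contributes at most
\[C\sum_{r\ge2}r^{z'-2+6\delta}\log^8r\le C\sum_{r\ge2}r^{-1-\eta+7\delta}<\infty.\]

Suppose now that $|r|^{z'}<\tau\le\tau_*$. Fix $b\in(1/z',1/z)$, and let $d$ be the least power of two with $d^2\ge\tau^b$. For large $\tau$, we have $d_0\le d\le d_*$ and $|r|\le d^{2/(bz')}$. The multiplicity of $d$ has mean at least $\tau^{1-bz}/4$. By Lemma \ref{lem: near}, $\E|F_{A_\tau}(r)|\le C\tau^{-5}$. There are at most $3\tau^2$ such $r$, so \eqref{eqn: summable} follows.

Normalize $\|\varphi\|=1$, and let $u(\tau)=\int_0^\tau e^{-\tau'\mathcal{G}}j(\varphi)\,\dd\tau'$. We have $u'=j(\varphi)-\mathcal{G}u$ and $\operatorname{Re}\langle u,\mathcal{G}u\rangle\ge0$. By \eqref{eqn: summable},
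\[\frac{\dd}{\dd\tau}\|u\|_2^2\le2|\langle j(\varphi),u\rangle|\le C\quad\text{ for }\tau\le\tau_*.\]
Thus the operator $\mathcal{P}=\tau_*^{-1}\int_0^{\tau_*}e^{-\tau\mathcal{G}}\,\dd\tau$ satisfies $\|\mathcal{P}j(\varphi)\|_2\le C\tau_*^{-1/2}$. It commutes with the dynamics, and
\[1-\mathcal{P}=\Big(\int_0^{\tau_*}(1-\tau/\tau_*)e^{-\tau\mathcal{G}}\,\dd\tau\Big)\mathcal{G}.\]
By \eqref{eqn: burke}, $\|\mathcal{G}h(\varphi,t)\|_2\le Cd_*^{2-2z}$. We arrive at the first of our two inequalities:
\begin{equation}\label{eqn: first}
\|h(\varphi,t)\|_2\le t\|\mathcal{P}j(\varphi)\|_2+\tau_*\|\mathcal{G}h(\varphi,t)\|_2\le C\big(td_*^{-1+\eta}+d_*^2\big).
\end{equation}
Choosing $d_*$ of order $t^{1/(3-\eta)}$, with $\eta$ small, completes the proof.
\end{proof}

\subsection{Pairing of the current with the auxiliary spin}
\begin{lemma}\label{lem: overlap}
For $d$ sufficiently large and $|k|\le d^{-2}$, we have $\big|\sum_xe^{ikx}\omega(j_0N_x)\big|\ge cd$.
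\end{lemma}
\begin{proof}
Let $g(x)=\omega(j_0\,\iota_x(n^3))$ and $\hat g=\sum_xe^{ikx}g(x)$. We must show that $|\hat g|\ge c$. Put $L=\lceil\log^2d\rceil$, and call a quantity negligible if it is smaller than every power of $1/d$. By (G2) and \eqref{eqn: N-decay}, the sum of $|g(x)|$ over $x\le-L$ and $x\ge Ld^2$ is negligible. By \eqref{eqn: step}, $g(x)=O(L/d)$ for $|x|\le4L$.

We first compute $g(4L)$. With $x,x'$ ranging over $(-L,4L]$, \eqref{eqn: step} gives
\[\iota_{4L}(n^3)=\iota_{-L}(f)+\sum_x\iota_{-L}(V_an^3)\sigma_x^a+\sum_{x<x'}\iota_{-L}(V_aV_bn^3)\sigma_x^a\sigma_{x'}^b+O(L^3d^{-3})\]
for some $f\in\B$ of bounded norm. The pairing of the first term with $j_0$ is negligible. Next, $\omega(j_0\sigma_x^a)$ vanishes for $x\notin\{0,1\}$, and the values at $0$ and $1$ cancel by reflection. In the linear sum, $j_0$ is isolated when $x<-L/2$. The other terms factorize by (G2), and then cancel.

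In the quadratic sum, the terms with $x<-L/2$ are negligible for the same reasons. Either $x'<-L/4$ and $j_0$ is isolated, or the expectation factorizes and the sum over $x'$ cancels. When $x\ge-L/2$, we may replace $\iota_{-L}(V_aV_bn^3)$ by its mean. By \eqref{eqn: V}, $\tr(V_af)=3d^{-1}\tr(n^af)$ for all $f$, and the spin-one part of $V_bn^3$ is $\frac{\sqrt3}{2d}\varepsilon_{b3c}n^c$. The mean is therefore $\frac{\sqrt3}{2}d^{-2}(1-d^{-2})\varepsilon_{ab3}$, and
\begin{equation}\label{eqn: g-initial}
g(4L)=\tfrac{\sqrt3}{2}\Upsilon d^{-2}+O(L^3d^{-3}).
\end{equation}

For $x\ge4L$, another application of \eqref{eqn: step} gives
\begin{align*}
\iota_{x+1}(n^3)-\iota_x(n^3)={}&\iota_{x-L}(V_an^3)\sigma_{x+1}^a+\iota_{x-2L}((V_0-1)n^3)\\
&+\sum_{x'=x-L+1}^x\iota_{x-2L}(V_bV_an^3)\sigma_{x'}^b\sigma_{x+1}^a+O(L^2d^{-3}).
\end{align*}
By \eqref{eqn: supports}, the remainder lies in $\Phi_d(\M_{>L})$. Its pairing with $j_0$ is thus $O(L^4d^{-5})$, by \eqref{eqn: second-order}. The other pairings factorize by (G2), and the first is negligible. By Schur's lemma, $(V_0-1)n^3$ and $V_aV_an^3$ are multiples of $n^3$, with coefficients $O(d^{-2})$. Hence
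\[g(x+1)-g(x)=\vartheta\,g(x-2L)+O(L^4d^{-5}),\]
where $\vartheta=O(d^{-2})$ does not depend on $x$.

Multiply by $e^{ikx}$ and sum over $4L\le x\le Ld^2$. Each partial sum of $e^{ikx}g(x)$ that appears equals $\hat g+o(1)$. Since $|e^{ik}-1|\le d^{-2}$, we get
\[|g(4L)|\le Cd^{-2}(|\hat g|+o(1)).\]
The result follows from \eqref{eqn: g-initial} and Lemma \ref{lem: upsilon}.
\end{proof}

\subsection{Finishing the argument}
\begin{proof}[Proof of Theorem \ref{thm: main}]
Proposition \ref{prop: upper}, applied to the wave packets \eqref{eqn: packets}, gives $\Gamma_t(k)\le Ct^{4/3+\epsilon}$ for all $k$. Since $\epsilon$ is arbitrary, the three upper bounds follow from \eqref{eqn: Gamma} and \eqref{eqn: variance}.

For the lower bounds, let $d$ be large and $|k|\le d^{-2}$. Let $\varphi=\varphi_m$, with $m$ so large that $|\langle j(\varphi),N(\varphi)\rangle|\ge cd$. This is possible by Lemma \ref{lem: overlap}. Let $\mu$ be the spectral measure of $j(\varphi)$. Differentiating \eqref{eqn: burke} at $t=0$ gives
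\[i\Li N(\varphi)=(\Phi_d-1)j(\varphi).\]
We split the inner product according to whether $|\Li|\le1/t$. On the first part, we use $\|N(\varphi)\|_2\le Cd^2$. On the second, we use the last display and the fact that $\Phi_d$ is a unitary commuting with $\Li$. This yields the second inequality:
\begin{equation}\label{eqn: second}
cd\le Cd^2\mu([-1/t,1/t])^{1/2}+2\int_{|\nu|>1/t}\frac{\mu(\dd\nu)}{|\nu|}.
\end{equation}
The measure $\mu$ has bounded mass, and Proposition \ref{prop: upper} gives $\mu([-\nu,\nu])\le C\nu^{2/3-\epsilon}$ for $0<\nu\le1$. Summing over dyadic intervals, the integral in \eqref{eqn: second} is at most $Ct^{1/3+\epsilon}$.

Choose $d=\lceil C't^{1/3+\epsilon}\rceil$, with $C'$ so large that the last term is at most half of the left side. Then $\mu([-1/t,1/t])\ge cd^{-2}$. The interval is closed, so this bound passes to the weak limit $m\to\infty$:
\[\mu_k([-1/t,1/t])\ge ct^{-2/3-2\epsilon}\quad\text{ for }|k|\le ct^{-2/3-2\epsilon}.\]
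By \eqref{eqn: Gamma}, $\Gamma_t(k)\ge ct^{4/3-2\epsilon}$ for the same $k$. By \eqref{eqn: variance}, $\omega(h_0(t)^2)\ge ct^{2/3-4\epsilon}$. Replacing $\epsilon$ by $\epsilon/5$ and taking $t$ large gives the lower bounds in \eqref{eqn: main1}--\eqref{eqn: main3}.
\end{proof}

\end{document}
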